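\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\calclayout

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Fl}{{\mathbb F_l}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\ot}{\otimes}
\newcommand{\op}{\oplus}
\newcommand{\sub}{\subset}
\newcommand{\rarrow}{\longrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\oF}{\overline F}
\newcommand{\oX}{\overline X}
\newcommand{\tX}{\widetilde X}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\spc}{sp}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{cor}{Corollary}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\theoremstyle{definition}
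\newtheorem*{ex}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Bogomolov's Freeness Conjecture]
{Koszul Duality for Toric Arrangements\\
and Bogomolov's Freeness Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bogomolov's conjecture that the Sylow subgroups of the absolute
Galois group of a field containing an algebraically closed subfield have
free commutator subgroups. More generally, the commutator subgroup of the
maximal pro-$l$ Galois group of such a field is free whenever the
multiplicative group of the field is divisible by all primes other than~$l$.
We first embed the Galois group into a product of pro-$l$ pure braid groups.
Then we pass to the associated graded coalgebra for a depth filtration and
study its cohomology by means of the Koszul complex of a toric arrangement.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
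\tableofcontents

\section*{Introduction}

\setcounter{subsection}{-1}
\subsection{{}}
Let $K$ be a field containing an algebraically closed subfield, $G_K$ its
absolute Galois group, and $l$ a prime number. F.~Bogomolov
conjectured in~\cite{Bog} that the (closed) commutator subgroup of a Sylow
pro-$l$-subgroup of $G_K$ is a free pro-$l$-group. Equivalently, if $F$ is
the fixed field of the Sylow subgroup, then the maximal abelian extension of
$F$ should have cohomological dimension at most~$1$, however large the
cohomological dimension of $K$ may be. In this paper we prove this conjecture.

\subsection{{}}
The conjecture belongs to the theory of mixed Tate motives with finite
coefficients. L.~Positselski~\cite{Pmot} identified these motives with
filtered Galois modules and showed that their $K(\pi,1)$-conjecture amounts
to the Koszul property of Galois cohomology. The underlying aim, stated in the
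epilogue of~\cite{Pmot}, is to find out what distinguishes absolute Galois
groups from other profinite groups. In this picture, Bogomolov's conjecture is
the counterpart of A.~Goncharov's conjecture~\cite{Gon1} that the part of
weight~$\ge2$ of the motivic Lie algebra of a field is free.

\subsection{{}}
The earlier results are either conditional or concern special classes of
fields and groups. Positselski~\cite{Pbog} deduced the conjecture from the
hypothesis that the ideal of Steinberg relations is a Koszul module over the
exterior algebra. Chernousov, Gille, and Reichstein~\cite{CGR} deduced it,
in characteristic zero, from a strong variant of Hilbert's 13th problem.
Quadrelli and Weigel~\cite{QW} established the freeness property for groups of
elementary type; see also~\cite{Feu}. Evidence coming from curves over
pseudo-algebraically closed fields was given by Jarden and Pop~\cite{JP}.

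\subsection{{}}
Denote by $G_F^{(l)}$ the maximal quotient pro-$l$-group of~$G_F$. Our main
result is the following one.

\begin{thm1}
Let $F$ be a field of characteristic different from~$l$ containing an
algebraically closed subfield. Assume that the group $F^*$ is divisible by
every prime number other than~$l$. Then the commutator subgroup of
$G_F^{(l)}$ is a free pro-$l$-group.
\end{thm1}

\begin{cor}[Bogomolov's conjecture]
Let $K$ be a field containing an algebraically closed subfield, and $l$ be any
prime number. Then every closed pro-$l$-subgroup of $G_K$, and in particular
every Sylow pro-$l$-subgroup, has a free commutator subgroup.
\end{cor}

The first step of the proof needs no divisibility assumption. Any $n$ distinct
elements of $F$ define a point of a configuration space, hence a homomorphism
from $G_F$ to the pro-$l$ pure braid group~$P_n$ (see~\ref{configurations}).

\begin{thm2}
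Let $F$ be a field of characteristic different from~$l$ containing an
algebraically closed subfield. Then the homomorphisms $G_F^{(l)}\rarrow P_n$
defined by the finite subsets of $F$ have trivial common kernel.
\end{thm2}

The statement of Theorem~1 is conjectured to hold without the divisibility
assumption, and there are further versions for arbitrary
fields~\cite[Section~1]{Pbog}. We do not prove these stronger conjectures,
nor the Koszulity conjectures of~\cite{Pmot}; see~\ref{remaining}.

\subsection{{}}
Let us outline the proof of Theorem~1. Let $N$ be the commutator subgroup.
By Theorem~2, it embeds into the fundamental group of the complement of all the
divisors $t^x=c$ in the universal cover of a large torus. The cohomology of
this complement is Koszul, and the coaugmentation filtration on the functions on
its fundamental group induces a \emph{depth filtration} on the functions on~$N$.
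It suffices to show that the associated graded coalgebra has no second
cohomology.

Two facts are used for this. Firstly, a function of degree $n>0$ on a braid
group has depth less than $n$ when pulled back along an $F$-point. Secondly,
a Koszul cocycle invariant under a suitable one-parameter group of translations of
the torus can be integrated along its orbits, and the coefficients of the primitive are
functions of the former kind. In degrees~$\ge2$ every cochain is a sum of such
invariant cochains. The summands need not be cocycles, and most of the work goes
into dealing with this.

The norm residue theorem is not used in the proofs.

\subsection{{}}
Several ideas come from earlier work. The passage from a group with Koszul
cohomology to a quadratic coalgebra is due to Positselski and
Vishik~\cite{PV,Pbog,Pmot}. The fields cut out by Galois actions on the pro-$l$
fundamental groups of punctured lines were studied by Anderson and
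Ihara~\cite{AI}; our proof of Theorem~2 uses the classical fixed point argument of
Smith and Borel. Section~\ref{koszul-secn} adapts familiar facts about fiber-type
arrangements and their iterated integrals~\cite{FR,Br}. The depth filtration is
Goncharov's~\cite{Gon2}, and the reduction of depth in~\ref{depth-drop} is modelled on
an elementary case of a phenomenon studied by Rudenko~\cite{Rud}. The use of toric
arrangements was suggested by the paper of Charlton, Radchenko, and
Rudenko~\cite{CRR} on multiple polylogarithms with rational coefficients. In that
setting one can decompose polynomials into powers of linear forms;
Lemma~\ref{pencils} is our substitute for this in characteristic~$l$.

\subsection{{}}
Section~\ref{koszul-secn} contains the preliminaries, and Theorem~2 is proved in
Section~\ref{braid-secn}. Toric arrangements are introduced in
Section~\ref{toric-secn}. The main vanishing result for their Koszul complexes
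is obtained in Section~\ref{vanishing-secn} and applied to Galois groups in
Section~\ref{depth-secn}. Section~\ref{conclusions-secn} deduces the Corollary.
Statements are referred to by the numbers of the subsections containing them.

\subsection*{Conventions}
We fix an algebraically closed field $k$ of characteristic different from~$l$ and
an isomorphism $e\colon\Q_l/\Z_l\rarrow\mu_{l^\infty}(k)$. For a connected
$k$-scheme $X$, we put $H^*(X)=H^*_{\text{\'et}}(X,\Fl)$ and denote by $\pi(X)$
the maximal quotient pro-$l$-group of $\pi_1(X)$. The Kummer class of an
invertible function $f$ is denoted by $\{f\}\in H^1(X)$. We use freely that
cohomology and fundamental groups are compatible with filtered limits of affine
schemes. Tensor products are taken over~$\Fl$ unless one of the factors is~$\Q_l$.

\section{Koszul Complexes of Punctured Lines}  \label{koszul-secn}

\subsection{Koszul complex}  \label{koszul-complex}
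Let $A=\Fl\op A^1\op A^2\op\dotsb$ be a graded algebra and $V\sub A^1$ be a
subspace. Denote by $C_n(V)\sub V^{\ot n}$ the common kernel of the $n-1$ maps
multiplying two adjacent factors into~$A^2$. Then $C(V)=\bigoplus_nC_n(V)$ is a
subcoalgebra of the tensor coalgebra. Put $A^?=C(A^1)$. The \emph{Koszul complex}
is $A^?\ot A$ with the differential
$$
 d\big((v_1\ot\dots\ot v_n)\ot a\big)=(v_1\ot\dots\ot v_{n-1})\ot v_na.
$$
We always grade it by the degree in~$A$. Notice that $C_{n+1}(V)$ is the space of
cocycles in $C_n(V)\ot V$.

The algebra $A$ is Koszul if and only if the cohomology of $A^?\ot A$ is spanned
by $1\ot1$ (see~\cite[Section~3]{Pbog}). This property is preserved by filtered
inductive limits. When it holds, the Koszul complex is a cofree resolution of
the trivial left $A^?$-comodule. So for a right $A^?$-comodule $M$ one has
\begin{equation}  \label{comodule-cohomology}
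 H^*(A^?,M)=H^*(M\ot A),
\end{equation}
the differential being induced by the component $M\rarrow M\ot A^1$ of the coaction.

\subsection{Schemes with Koszul cohomology}  \label{koszul-cohomology}
For a pro-$l$-group $P$, let $\O(P)$ be the Hopf algebra of locally constant
functions $P\rarrow\Fl$. The $n$-th term of its \emph{coaugmentation filtration}
is the annihilator of the $(n+1)$-th power of the augmentation ideal. This filtration is
exhaustive, and $\gr\O(P)$ is a connected graded Hopf algebra. The iterated
comultiplication embeds $\gr_n\O(P)$ into $H^1(P,\Fl)^{\ot n}$, functorially
in~$P$.

\begin{thm}[\cite{PV,Pmot}]
Let $X$ be a connected scheme such that the algebra $H^*(X)$ is Koszul. Then the
universal pro-$l$-cover of $X$ has no cohomology in positive degrees, and the
above embedding identifies $\gr\O(\pi(X))$ with $H^*(X)^?$.
\end{thm}

\begin{proof}
Apply \cite[Section~8, Corollary]{Pmot} to the iterated extensions of the
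constant sheaf in the derived category of \'etale sheaves on~$X$. It says that
$H^*(\pi(X),M)=H^*(X,M)$ for all finite $\Fl[\pi(X)]$-modules~$M$. Passing to the
limit $M=\O(\pi(X))$, we get the first assertion. The second one is the statement
that, for a conilpotent coalgebra with Koszul cohomology, the associated graded coalgebra is
quadratic dual to the cohomology algebra; see~\cite{PV} or
\cite[Section~2, Theorem and its proof]{Pmot}.
\end{proof}

\subsection{Layers}  \label{layers}
We say that a graded commutative algebra $A$ is a \emph{layer} over its
subalgebra $B$ \emph{with fiber} $E\sub A^1$ if the multiplication induces an
isomorphism $A\simeq B\op(E\ot B)$ and $E\cdot E\sub E\cdot B^1$. Then $E\cdot B$ is
an ideal, and there is a retraction of algebras $\spc\colon A\rarrow B$
annihilating~$E$. It acts on the Koszul complexes, too.

Let $U\sub B^1$ and $E_0\sub E$ be subspaces such that
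$E_0\cdot E_0\sub E_0\cdot U$. Put $V=U\op E_0$. Let
$\partial\colon C(V)\rarrow C(V)\ot E_0$ be the map that detaches the last tensor
factor and projects it to~$E_0$.

\begin{lem}
The map $\partial$ is surjective, and its kernel is $C(U)$.
\end{lem}

\begin{proof}
For $\omega\in C(V)\ot B$, the component of $d\omega$ in $C(V)\ot E\ot B$ is
$(\partial\ot1)\omega$. We prove both assertions by induction on the length of
tensors. If $f\in C_{n+1}(V)$ and $\partial f=0$, then $f$ is a cocycle in
$C_n(V)\ot U$. Hence $(\partial\ot1)f=0$, so $f\in C_n(U)\ot U$ and
$f\in C_{n+1}(U)$.

Now let $\omega\in C_n(V)\ot E_0$. Then $d\omega\in C_{n-1}(V)\ot E_0\ot U$, so
there is $\omega'\in C_n(V)\ot U$ with $(\partial\ot1)\omega'=-d\omega$.
Subtracting $\spc\omega'$, we may assume that $\spc\omega'=0$. The cocycle
$\eta=d(\omega+\omega')$ lies in $C(V)\ot B$. Hence $(\partial\ot1)\eta=0$ and
$\eta\in C(U)\ot B$. Thus $\eta=\spc\eta=d\spc(\omega+\omega')=0$. So
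$\omega+\omega'$ belongs to $C_{n+1}(V)$, and $\partial$ maps it to~$\omega$.
\end{proof}

\begin{cor}
Let $B_0\sub B$ be a graded subalgebra containing $U$, and put
$A_0=B_0\op(E_0\ot B_0)$. Then the kernel of the morphism of complexes
$\spc\colon C(V)\ot A_0\rarrow C(U)\ot B_0$ has a contracting homotopy commuting with
all the automorphisms of $A_0$ that preserve $B_0$ and fix $V$ pointwise.
In particular, $A$ is Koszul if $B$ is.
\end{cor}

\begin{proof}
Let $J$ be the kernel of $\spc\colon C(V)\rarrow C(U)$. The complex in question is
the direct sum of the subspace $J\ot B_0$ and the subcomplex $C(V)\ot E_0\ot B_0$.
By Lemma, the component $\partial\ot1$ of the differential is an isomorphism
from the former to the latter. Its inverse, extended by zero on $J\ot B_0$, is the
homotopy. For the last assertion, take $U=B^1$, $E_0=E$, and $B_0=B$.
\end{proof}

\subsection{Iterated integrals}  \label{integrals}
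Take $U=B^1$ and $E_0=E$. By Lemma~\ref{layers}, there are unique linear maps
$I\colon E^{\ot n}\rarrow A^?_n$ such that $I(1)=1$ and
$$
 \partial I(w\ot v)=I(w)\ot v,\qquad \spc I(w\ot v)=0
 \qquad\text{for $w\in E^{\ot n}$, \ $v\in E$.}
$$
The uniqueness has two consequences. The maps $I$ commute with \emph{morphisms
of layers}, i.~e., algebra morphisms respecting the subalgebras and the fibers.
Besides, $I(w)=w$ for $w\in C(E)$, as one sees by induction.

\subsection{Punctured lines}  \label{punctured}
Let $X'$ be a filtered limit of smooth connected affine varieties over a separably
closed field containing~$k$. Let $y_1,\dots,y_n$ be functions on $X'$ with invertible
differences. Denote by $X$ the complement of the sections $s=y_i$ in the affine
line over $X'$ with the coordinate~$s$. We call $X$ a \emph{punctured line}
over~$X'$. By the homotopy invariance and the Gysin sequence,
$H^*(X)=H^*(X')\op(E\ot H^*(X'))$, where $E$ has the basis $\{s-y_i\}$.

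Since affine curves over $k$ have no second cohomology, one has $\{f\}^2=0$ and
$\{f\}\{1-f\}=0$ whenever these classes are defined. Taking $f=(s-y)/(z-y)$, we get
\begin{equation}  \label{arnold}
 \{s-y\}\{s-z\}=(\{s-y\}-\{s-z\})\{y-z\}
\end{equation}
for any three functions with invertible differences. So $H^*(X)$ is a layer over
$H^*(X')$ with fiber~$E$.

\begin{lem}
If $H^*(X')$ is Koszul, then so is $H^*(X)$, and the kernel of
$\pi(X)\rarrow\pi(X')$ is a free pro-$l$-group whose first cohomology is~$E$.
\end{lem}

\begin{proof}
The first assertion is Corollary~\ref{layers}. Let $Y$ be the pull-back of $X$ to
the universal pro-$l$-cover of~$X'$. By Theorem~\ref{koszul-cohomology}, we have
$H^*(Y)=\Fl\op E$. So $Y$ is connected, and the kernel in question is $\pi(Y)$.
It is free, since $H^2(\pi(Y),\Fl)$ embeds into $H^2(Y)=0$.
\end{proof}

\subsection{Configurations}  \label{configurations}
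Let $M_n$ be the $k$-variety of $n$-tuples $(z_1,\dots,z_n)$ of distinct points
of the affine line, up to translation, and put $P_n=\pi(M_n)$. The variety $M_{n+1}$
is a punctured line over~$M_n$. Hence $H^*(M_n)$ is Koszul. It is the quotient of
the exterior algebra on the classes $a_{ij}=a_{ji}=\{z_i-z_j\}$ by Arnold's
relations
$$
 a_{ij}a_{jm}+a_{jm}a_{mi}+a_{mi}a_{ij}=0.
$$
Indeed, these hold by~\eqref{arnold} and suffice to express any monomial in the
basis provided by~\ref{punctured}.

A \emph{configuration} on a connected $k$-scheme $X$ is a tuple
$y=(y_1,\dots,y_n)$ of functions with invertible differences. It defines a morphism
$X\rarrow M_n$ and a homomorphism $\rho_y\colon\pi_1(X)\rarrow P_n$, up to conjugation.

\begin{cor}
In the situation of Lemma~\ref{punctured} with $n\ge1$, the configuration $(y_1,\dots,y_n,s)$
defines a homomorphism $\pi(X)\rarrow P_{n+1}$ that is injective on the kernel of
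$\pi(X)\rarrow\pi(X')$.
\end{cor}

\begin{proof}
This kernel is mapped into the kernel of $P_{n+1}\rarrow P_n$. Both are free, and the
map is an isomorphism on~$H^1$. So it is an isomorphism.
\end{proof}

\section{Embedding into Braid Groups}  \label{braid-secn}

Let $F\supset k$ be a field with a separable closure~$\oF$. Denote by
$H_F\sub G_F$ the common kernel of the homomorphisms $\rho_y$ for all the
configurations on $\Spec F$. We will show that
\begin{equation}  \label{kernel-inclusion}
 H_F\sub H_{F'}\quad\text{for every cyclic extension $F'/F$ of degree~$l$.}
\end{equation}
Every finite Galois $l$-extension of $F$ is a tower of such extensions, so it will
follow that $H_F$ acts trivially on it. This is Theorem~2.

\subsection{A hyperplane complement}  \label{hyperplanes}
Write $F'=F(\theta)$ with $\theta^l\in F$. For $u\in F'$, let $\lan u\ran$ be
the corresponding element of degree one in the symmetric algebra of the
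$F$-vector space~$F'$. Let $X$ be the spectrum of the $F$-algebra generated by
all the ratios $\lan u\ran/\lan v\ran$, $v\ne0$. Thus $X$ is the complement of all the
$F$-rational hyperplanes in a projective space of dimension $l-1$, with the affine
coordinates $t_i=\lan\theta^i\ran/\lan1\ran$. Put $\oX=X\times_F\oF$.

\begin{lem}
The algebra $H^*(\oX)$ is Koszul. The homomorphisms $\rho_y$, where $y$ runs over
the configurations on $X$, have trivial common kernel on $\pi(\oX)$.
\end{lem}

\begin{proof}
An affine hyperplane has an equation $t_i=y$ with $y$ of degree~$\le1$ in
$t_1,\dots,t_{i-1}$. Take finitely many $F$-rational hyperplanes, including all
$t_i=0$. For $i=l-1,\dots,2$ successively, and for any two equations $t_i=y$ and
$t_i=z$ in our set with $y-z$ nonconstant, add the hyperplane $y=z$. The complement
of the resulting finite set is a tower of punctured lines defined over~$F$.
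Apply Lemma~\ref{punctured} and Corollary~\ref{configurations} to this tower
over~$\oF$, and pass to the limit.
\end{proof}

\subsection{The fixed point}  \label{fixed-point}
The rule $\lan u\ran\mapsto\lan\theta u\ran$ defines an automorphism $g$ of $X$
of order~$l$. It fixes the point $x\colon\Spec F'\rarrow X$ given by
$\lan u\ran/\lan v\ran\mapsto u/v$. Since the multiplication by $\theta$ has distinct
eigenvalues, $g$ has finitely many fixed points in the projective space.

Let $\tX$ be the universal pro-$l$-cover of~$\oX$. View $x$ as an $\oF$-point of $\oX$ and choose
a point $\tilde x\in\tX(\oF)$ over it. Let $\tilde g$ be the lifting of $g$ to an
$\oF$-automorphism of $\tX$ fixing~$\tilde x$. It generates a group $Z$ of order~$l$.

\begin{lem}
The point $\tilde x$ is the only fixed point of $\tilde g$ in $\tX(\oF)$.
\end{lem}

\begin{proof}
The scheme $\tX$ is a filtered limit of $Z$-varieties $Y$, each finite over an open
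subset of the projective space. So the fixed loci $Y^Z$ are finite. Let
$j$ be the open embedding of $Y\setminus Y^Z$. The stalks of the direct image of $j_!\Fl$
on $Y/Z$ are free $\Fl[Z]$-modules. Hence the equivariant cohomology
$H^n_Z(Y,j_!\Fl)$ is the cohomology of a sheaf on $Y/Z$, and vanishes for $n>2(l-1)$.
Thus the map $H^{2l}_Z(Y)\rarrow H^{2l}_Z(Y^Z)$ is surjective.

If $\tilde g$ had two fixed points, we would obtain in the limit a surjection
$H^{2l}_Z(\tX)\rarrow H^{2l}(Z,\Fl)^{\op2}$. But $\tX$ is acyclic by
Lemma~\ref{hyperplanes} and Theorem~\ref{koszul-cohomology}, so
$H^{2l}_Z(\tX)=H^{2l}(Z,\Fl)$ is one-dimensional.
\end{proof}

\subsection{Proof of Theorem~2}
The Galois group $\Delta$ of $\tX$ over $X$ is an extension of $G_F$ by
$\pi(\oX)$. The homomorphisms $\rho_y$ for the configurations on $X$ factorize
through~$\Delta$; let $H\sub\Delta$ be their common kernel.

Every element $\sigma\in H_F$ lifts to~$H$. Indeed, finitely many configurations
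on $X$ are defined on the complement $X_0$ of finitely many hyperplanes. As $F$ is
infinite, $X_0$ has an $F$-point. The image of $\sigma$ under the related section
$G_F\rarrow\pi_1(X_0)$ is annihilated by these $\rho_y$, by the definition
of~$H_F$. The map $\pi_1(X)\rarrow\pi_1(X_0)$ is surjective, and the claim follows
by compactness.

The conjugation by $\tilde g$ preserves $H$, since $g$ permutes the configurations.
It acts trivially on the quotient group $G_F$ of~$\Delta$. By
Lemma~\ref{hyperplanes}, $H$ embeds into this quotient. So $\tilde g$ commutes
with~$H$, and $H$ fixes the closed point $\tilde x$ by Lemma~\ref{fixed-point}.

The stabilizer of $\tilde x$ in $\Delta$ is the image of
$x_*\colon G_{F'}\rarrow\Delta$. We conclude that $\sigma\in G_{F'}$ and
$x_*(\sigma)\in H$ for all $\sigma\in H_F$. Finally, any configuration $(y_i)$ on
$\Spec F'$ is the value at $x$ of the configuration $(\lan y_i\ran/\lan1\ran)$
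on~$X$. Hence $\sigma\in H_{F'}$, which proves~\eqref{kernel-inclusion}. \qed

\section{Toric Arrangements}  \label{toric-secn}

\subsection{Cohomology algebra}  \label{toric-cohomology}
Let $L$ be a $\Q$-vector space and $k[L]$ be its group algebra, with the basis
$t^x$, $x\in L$. Put
$$
 X_L=\Spec k[L]\big[(1-ct^x)^{-1}: c\in k^*,\ x\ne0\big],\qquad A_L=H^*(X_L).
$$
All the classes $\{ct^x\}$ vanish. For a line $\lambda\sub L$, let
$V_\lambda\sub A^1_L$ be the span of the classes $\{1-ct^x\}$ with
$0\ne x\in\lambda$. Each of them is a linear combination of the classes
$\{1-c't^{x/m}\}$, for any given integer $m\ne0$. By~\eqref{arnold},
\begin{equation}  \label{toric-arnold}
 \{1-bt^x\}\{1-ct^y\}=\big(\{1-bt^x\}-\{1-ct^y\}\big)\{1-bc^{-1}t^{x-y}\}
\end{equation}
for $x\ne y$, while the left hand side vanishes for $x=y$.

\begin{lem}
Let $L'\sub L$ be a hyperplane. Then $A_L$ is a layer over $A_{L'}$ with fiber
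$\bigoplus_{\lambda\not\sub L'}V_\lambda$. For distinct lines
$\lambda,\mu\not\sub L'$ one has
$$
 V_\lambda\cdot V_\lambda=0,\qquad
 V_\lambda\cdot V_\mu\sub(V_\lambda\op V_\mu)\cdot V_{(\lambda+\mu)\cap L'}.
$$
The algebra $A_L$ is Koszul and vanishes in degrees greater than $\dim L$.
\end{lem}

\begin{proof}
Choose $x\notin L'$ and put $s_n=t^{x/n}$. The scheme $X_L$ is the limit over $n$ of
the lines over $X_{L'}$ with the coordinate $s_n$, punctured at $0$ and at all
$ct^y$ with $c\in k^*$, $y\in L'$. The class $\{s_n\}$ dies in the limit. The
transition map takes $\{s_n-ct^y\}$ to the sum of the classes
$\{s_{nm}-c't^{y/m}\}$ with $c'^m=c$, taken with a multiplicity prime to~$l$. These maps are
injective on the span of such classes, and preserve the line
$\lambda=\Q(x/n-y)$. This proves the first assertion. The second one follows
from~\eqref{toric-arnold} applied to $x\in\lambda$ and $y\in\mu$ with $x-y\in L'$.
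The last one follows from Corollary~\ref{layers} by induction on the dimension and
passage to the limit.
\end{proof}

In particular, $A_{L_0}$ is a subalgebra of $A_L$ for any subspace $L_0\sub L$.
Until the end of Section~\ref{vanishing-secn}, we assume that $L$ has finite
dimension~$r$.

\subsection{Translations}  \label{translations}
The group $L^\vee=\Hom_\Q(L,\Q_l)$ acts on $X_L$ by the rule
$t^x\mapsto e(\gamma(x))\,t^x$. This makes $A_L$ a discrete $L^\vee$-module. The action
on $V_\lambda$ factorizes through $\lambda^\vee\simeq\Q_l$. A form $\gamma\in L^\vee$ is
called \emph{rational} if it takes values in~$\Q$. By a \emph{lattice} we mean a compact
open subgroup of~$L^\vee$. Invariants of a subgroup or an element are denoted by a
superscript; $\O_c$ stands for locally constant functions with compact support.

\begin{lem}
The $\lambda^\vee$-module $V_\lambda$ is a filtered union of direct sums of copies
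of $\O_c(\lambda^\vee)$. If $x\in\lambda$ and $\delta(x)=1$, then $V_\lambda^\delta$ is
spanned by the classes $\{1-ct^{x/m}\}$ with $m$ prime to~$l$.
\end{lem}

\begin{proof}
Let $V_x$ be the span of the classes $\{t^{x/l^a}-c\}$, $a\ge0$. Let $\Xi$ be the
locally compact space of sequences $(c_0,c_1,\dots)$ in the discrete set $k^*$ with
$c_{a+1}^l=c_a$. By the proof of Lemma~\ref{toric-cohomology}, one can identify $V_x$
with $\O_c(\Xi)$, assigning to $\{t^{x/l^a}-c\}$ the characteristic function of the
subset $c_a=c$. The group $\lambda^\vee$ acts on $\Xi$ freely with open orbits, and the
orbits of $\Z_l\delta$ are the subsets $c_0=c$. It remains to notice that $V_\lambda$ is
the filtered union of the spaces $V_{x/m}$ with $m$ prime to~$l$.
\end{proof}

\subsection{Subarrangements}  \label{subarrangements}
For a set $R$ of lines in $L$, put $V_R=\bigoplus_{\lambda\in R}V_\lambda$ and let
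$A_R\sub A_L$ be the subalgebra generated by~$V_R$. A \emph{$j$-flat} of $R$ is a
$j$-dimensional subspace spanned by lines from~$R$. We call $R$ \emph{supersolvable}
if there is a complete flag $0=L_0\sub\dots\sub L_r=L$ such that
$(\lambda+\mu)\cap L_{i-1}\in R$ for any two distinct lines $\lambda,\mu\in R$ of the same
\emph{level}~$i$, that is, contained in $L_i$ but not in~$L_{i-1}$.

Recall that a discrete module over a pro-$l$-group $P$ (always an $\Fl$-vector space) is injective if and only if
it is a direct sum of copies of $\O(P)$. Injectivity is preserved by filtered unions and by
restriction to closed subgroups.

\begin{lem}
Let $R$ be supersolvable, and let $\gamma_1,\dots,\gamma_j\in L^\vee$ be linearly
independent on every $j$-flat of~$R$. Then $A_R^j$ is an injective module over
$\Z_l\gamma_1+\dots+\Z_l\gamma_j$.
\end{lem}

\begin{proof}
By Lemma~\ref{toric-cohomology} and induction along the flag, the multiplication
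identifies $A^j_R$ with the direct sum of the spaces
$V_{\lambda_1}\ot\dots\ot V_{\lambda_j}$ over all sequences of lines from $R$ of strictly decreasing
levels. Put $W=\lambda_1\op\dots\op\lambda_j$. By Lemma~\ref{translations}, the related
summand is a filtered union of direct sums of copies of $\O_c(W^\vee)$. Our group maps
isomorphically onto an open subgroup of~$W^\vee$.
\end{proof}

\subsection{Integration along a dominant form}  \label{dominant}
For a set of lines $R$ and a lattice $\Gamma$, consider the subcomplex
$$
 K(R,\Gamma)=C(V_R^\Gamma)\ot A_R
$$
of the Koszul complex of~$A_L$. It is a complex of $\Gamma$-modules, the action on the
first factor being trivial. It grows when $R$ is enlarged or $\Gamma$ is made smaller.

A rational form $\delta\in\Gamma$ is said to be \emph{dominant} for $(R,\Gamma)$ if
$|\gamma(x)|\le|\delta(x)|$ for all $\gamma\in\Gamma$ and $x\in\lambda\in R$. Here and
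below the absolute value is $l$-adic. Such a form does not vanish on any line
from~$R$, and $V_R^\delta=V_R^\Gamma$. For any rational $\delta$ not vanishing on the lines from $R$, put
$$
 R[\delta]=\{(\lambda+\mu)\cap\Ker\delta:\lambda,\mu\in R,\ \lambda\ne\mu\}.
$$

\begin{lem}
If $\delta$ is dominant for $(R,\Gamma)$, then the embedding of complexes of
$\Gamma$-modules $K(R,\Gamma)^\delta\rarrow K(R\cup R[\delta],\Gamma)$ is homotopic to a
morphism vanishing in positive degrees.
\end{lem}

\begin{proof}
Consider $A_L$ as a layer over $A_{\Ker\delta}$. Put $B_0=A_{R[\delta]}$,
$U=V_{R[\delta]}^\Gamma$, and $E_0=V_R^\Gamma=V_R^\delta$. By Lemma~\ref{translations}, any
finite subset of $E_0$ lies in the span of the classes $\{1-ct^x\}$ with
$x\in\lambda\in R$ and $\delta(x)=1/m$, for a single $m$ prime to~$l$. These monomials
$t^x$ are $\Gamma$-invariant by dominance. So~\eqref{toric-arnold} shows that
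$E_0\cdot E_0\sub E_0\cdot U$.

By Lemma~\ref{toric-cohomology}, $A_{R\cup R[\delta]}=B_0\op(V_R\ot B_0)$. As $\delta$ acts
trivially on $B_0$, we have
$$
 K(R\cup R[\delta],\Gamma)^\delta=C(U\op E_0)\ot\big(B_0\op(E_0\ot B_0)\big).
$$
By Corollary~\ref{layers}, the identity endomorphism of this complex is
$\Gamma$-equivariantly homotopic to~$\spc$. But $\spc$ annihilates $V_R$, so it vanishes on
$K(R,\Gamma)$ in positive degrees.
\end{proof}

\section{Vanishing of Second Cohomology}  \label{vanishing-secn}

Put $\E=\{l^{\,n!}:n\ge1\}$.

\subsection{Pencils of one-parameter subgroups}  \label{pencils}
The following lemma decomposes a cochain into invariant ones. Its second assertion
will allow us to repeat the procedure.

\begin{lem}
Let $\Delta$ be a free $\Z_l$-module with a basis $\gamma_1,\dots,\gamma_j$, where
$j\ge2$, and $M$ be an injective discrete $\Delta$-module. Then the summation map
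$$
 \textstyle\bigoplus_{\eps\in\E}M^{\gamma_2+\eps\gamma_1}\rarrow M
$$
is surjective, and its kernel is injective over
$\Delta'=\Z_l\gamma_2+\dots+\Z_l\gamma_j$.
\end{lem}

\begin{proof}
We may assume that $M=\O(\Delta)$. Put $\delta=\gamma_2+\eps\gamma_1$. Since $\Delta'$
embeds into $\Delta/\Z_l\delta$, the module $M^\delta=\O(\Delta/\Z_l\delta)$ is injective
over~$\Delta'$. On the $\Delta'$-invariants, our map becomes the surjection
$\bigoplus_\eps\O(\Z_l/\eps)\rarrow\O(\Z_l)$.

A morphism of injective modules over a pro-$l$-group that is surjective on the
invariants is a split epimorphism. Indeed, choose a subspace in the invariants of the
source that maps isomorphically onto the invariants of the target. Its injective envelope in
the source maps isomorphically onto the target.
\end{proof}

\begin{ex}
Let $L=\Q^2$, with the coordinate monomials $t_1$, $t_2$ and the axes $\lambda$, $\mu$.
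Take $\gamma_1=(0,1)$ and $\gamma_2=(1,1)$. By Lemma, any product
$\{1-t_1^{1/l^a}\}\{1-t_2^{1/l^b}\}\in V_\lambda\ot V_\mu$ is a sum of classes each invariant
under some $\delta=(1,1+\eps)$. By the proof in~\ref{dominant}, these lie in the ideal
generated by the classes $\{1-ct_i^{1/m}\}$ with $m$ prime to~$l$. So the product
vanishes once the $l$-th roots of the functions $1-ct_i^{1/m}$ are adjoined. This is
the simplest case of our argument, and it explains the divisibility assumption in
Theorem~1.
\end{ex}

\subsection{Thin sets}  \label{thin}
Integrating along all the forms of a pencil produces infinite sets of lines. We need to
know that dominant forms still exist for them.

Call a set of lines in a finite-dimensional $\Q$-vector space \emph{thin} if there are
finitely many polynomial maps from $\Q^m$ to this space such that every line in the set
is spanned by a nonzero value of one of them at a point of~$\E^m$. Finite sets, subsets of thin sets, and finite
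unions of thin sets are thin. If $R$ is thin, then so are
\begin{itemize}
\item the set of $j$-flats of $R$, viewed as lines in $\bigwedge^jL$;
\item the set $\bigcup_{\eps\in\E}R[\gamma+\eps\gamma']$, for any rational forms
$\gamma$, $\gamma'$ for which it is defined.
\end{itemize}
Indeed, $x_1\wedge\dots\wedge x_j$ and $\delta(y)x-\delta(x)y$ are polynomial expressions.
Using the second property with $\gamma'=0$ and descending along a flag, one embeds any
thin set into a thin supersolvable one.

\begin{lem}
The closure of a thin set in the $l$-adic projective space consists of rational points.
In particular, it is countable.
\end{lem}

\begin{proof}
Consider a convergent sequence of lines spanned by nonzero vectors
$v(l^{n_1!},\dots,l^{n_m!})$, with a fixed polynomial map~$v$. Passing to a subsequence,
we may assume that each $n_a$ is constant or tends to infinity, and that the order
relations between the $n_a$ do not change. Substituting the constants and identifying equal
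variables, we reduce to the case of a nonzero polynomial map with $n_1<\dots<n_m$ and
$n_1\to\infty$ (or with $m=0$). Then $n_{a+1}!/n_a!\to\infty$. So one of the monomials
occurring in $v$ has the property that the ratios of all the others to it tend to zero. The limit line
is spanned by the coefficient of this monomial.
\end{proof}

For a thin set $R$, denote by $\F_j(R)$ the closure of the set of $j$-flats in the
Grassmannian of $L\ot_\Q\Q_l$. It is compact and countable. We will use the following
consequence.

\smallskip\noindent
$(*)$ \emph{Suppose given fewer than $j$ forms that are linearly independent on every
$W\in\F_j(R)$. Then the forms $\gamma$ that can be added to them without losing this property
form a dense open subset of~$L^\vee$.}
\smallskip

Indeed, this subset is open by compactness, and its complement is a countable union of proper subspaces. So
any finite number of such conditions can be satisfied by a rational form.

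\subsection{Choice of the pencils}  \label{choice}

\begin{lem}
Let $R$ be a thin set of lines spanning~$L$. There exist rational forms
$\gamma_1,\dots,\gamma_r$ and thin sets $R=R_r\sub R_{r-1}\sub\dots\sub R_1$ such that
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item for every $j$, the forms $\gamma_1,\dots,\gamma_j$ are linearly independent on all the
$j$-flats of~$R$;
\item $\gamma_i$ does not vanish on any line from $\F_1(R_i)$, and
$|\gamma_a(x)|\le|\gamma_i(x)|$ for all $a<i$ and $x\in\lambda\in R_i$;
\item $R_i\supset R_{i+1}[\delta]$ for all $i<r$ and
$\delta\in D_i=\{\gamma_{i+1}+\eps\gamma_i:\eps\in\E\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\gamma_r$ not vanishing on the lines from $\F_1(R)$, and proceed by descending
induction on~$i$. Using~$(*)$, choose a rational form $\gamma_i$ so that
\begin{itemize}
\item $\gamma_i,\dots,\gamma_j$ are linearly independent on every $W\in\F_j(R)$, for all $j\ge i$;
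\item $\gamma_i$ does not vanish on any line from $\F_1(R_{i+1})$;
\item $\gamma_i$ and $\gamma_{i+1}$ are linearly independent on every $W\in\F_2(R_{i+1})$.
\end{itemize}
In the last condition, $\gamma_{i+1}$ is nonzero on $W$ because $W$ contains a line from
$\F_1(R_{i+1})$. For each $j>i$, the ratio $\gamma_i/\gamma_j$ is bounded on the compact set $\F_1(R_j)$.
Multiplying $\gamma_i$ by a power of $l$, we make these ratios at most~$1$ in absolute
value. Then $|\delta(x)|=|\gamma_{i+1}(x)|$ for $\delta\in D_i$ and $x\in\lambda\in R_{i+1}$, so
we can define the thin set
$$
 \textstyle R_i=R_{i+1}\cup\bigcup_{\delta\in D_i}R_{i+1}[\delta].
$$
A line from $\F_1(R_i)$ either belongs to $\F_1(R_{i+1})$, or lies in some
$W\in\F_2(R_{i+1})$ and is annihilated by $\gamma_{i+1}+\eps\gamma_i$ with
$\eps\in\E\cup\{0\}$. In both cases $\gamma_i$ does not vanish on it.
\end{proof}

\subsection{The vanishing result}  \label{vanishing}
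It will be important that the set $R^+$ below does not depend on the lattice.

\begin{prop}
For every thin set $R$ there is a thin set $R^+\supset R$ with the following property.
For every lattice $\Gamma^+$ there is a lattice $\Gamma\supset\Gamma^+$ such that the map
$$
 H^2K(R,\Gamma)\rarrow H^2K(R^+,\Gamma^+)
$$
is zero.
\end{prop}

\begin{proof}
We may assume that $r\ge2$ and, enlarging $R$, that $R$ is supersolvable and spans~$L$.
Apply Lemma~\ref{choice} and put $R^+=R_1$. By~(a), the forms $\gamma_i$ are a basis of~$L^\vee$.

Given $\Gamma^+$, divide all the $\gamma_i$ by the same large power of~$l$. This preserves
(a--c), and by~(b) and compactness we can achieve that $|\gamma(x)|\le|\gamma_i(x)|$ for all $i$, all
$\gamma\in\Gamma^+$, and $x\in\lambda\in R_i$. Put
$$
 \Gamma_i=\Gamma^++\Z_l\gamma_1+\dots+\Z_l\gamma_i,\qquad
 K_i=K(R_i,\Gamma_i),\qquad\Gamma=\Gamma_r.
$$
Then $K(R,\Gamma)=K_r\sub\dots\sub K_1\sub K(R^+,\Gamma^+)$. Every $\delta\in D_i$ is dominant
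for $(R_{i+1},\Gamma_{i+1})$. Hence, by~(c) and Lemma~\ref{dominant},
\begin{equation}  \label{homotopy}
\begin{array}{l}
\text{for $\delta\in D_i$, the embedding of complexes of $\Gamma_i$-modules $(K_{i+1})^\delta\rarrow K_i$}\\
\text{is homotopic to a morphism vanishing in positive degrees.}
\end{array}
\end{equation}

For $0\le i\le r-1$, define functors $Z_i$ on discrete $\Gamma_{i+1}$-modules by the rules
$Z_0(M)=M$ and
\begin{equation}  \label{syzygies}
 \textstyle Z_i(M)=\Ker\big(\bigoplus_{\delta\in D_i}Z_{i-1}(M^\delta)\rarrow Z_{i-1}(M)\big).
\end{equation}
They are additive and left exact, so $Z_{i-1}(M^\delta)=Z_{i-1}(M)^\delta$. If $M$ is a
$\Gamma$-module, then so is $Z_i(M)$, by functoriality.

Let $M=K_r^j$ be the term of degree $j\le r$ of~$K_r$. It is a direct sum of copies of
$A_R^j$, hence is injective over $\Z_l\gamma_1+\dots+\Z_l\gamma_j$ by~(a) and
Lemma~\ref{subarrangements}. Applying Lemma~\ref{pencils} repeatedly, we see that for
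$1\le i<j$ the map in~\eqref{syzygies} is surjective and $Z_i(M)$ is injective over
$\Z_l\gamma_{i+1}+\dots+\Z_l\gamma_j$.

Let us show by descending induction on $i=r,\dots,1$ that the map
$$
 H^{i+1}Z_{i-1}(K_r)\rarrow H^{i+1}Z_{i-1}(K_i)
$$
is zero. For $i=1$ this proves the proposition. For $i=r$ it holds since $K_r^{r+1}=0$.

Let $i<r$, and let $c$ be a cocycle of degree $i+1$ in $Z_{i-1}(K_r)$. By the surjectivity
just proved, with $j=i+1$, it is a finite sum $c=\sum_{\delta\in D_i}c_\delta$ of cochains
$c_\delta\in Z_{i-1}((K_r)^\delta)$. The collection $(dc_\delta)$ is a cocycle of degree $i+2$ in
$Z_i(K_r)$. By the induction assumption, it is the coboundary of a cochain
$(b_\delta)\in Z_i(K_{i+1})$. This means that $b_\delta\in Z_{i-1}((K_{i+1})^\delta)$,
$\sum_\delta b_\delta=0$, and $db_\delta=dc_\delta$. Thus
$$
 \textstyle c=\sum_\delta(c_\delta-b_\delta),
$$
where each summand is a cocycle in $Z_{i-1}((K_{i+1})^\delta)$. Applying the additive functor
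$Z_{i-1}$ to~\eqref{homotopy}, we conclude that each summand is a coboundary in
$Z_{i-1}(K_i)$.
\end{proof}

\section{Depth Filtration}  \label{depth-secn}

In this section, $F\supset k$ is a field satisfying the assumptions of Theorem~1. Let
$F_\infty$ be obtained by adjoining to $F$ the $l$-power roots of all its elements. By Kummer
theory, $N=\pi(\Spec F_\infty)$ is the commutator subgroup of~$G_F^{(l)}$.

\subsection{The associated graded coalgebra}  \label{graded-coalgebra}
The elements of $F_\infty^*$ having an $l^a$-th power in $F$ for some $a$ form a group. It is
divisible, by the assumption on~$F^*$. Its divisible subgroup $k^*$ contains all its
torsion. So this group is a product of $k^*$ and a $\Q$-vector space~$L$. We write $L$ additively
and denote by $u^x\in F_\infty^*$ the element corresponding to $x\in L$. Put
$\Lambda=\{x\in L:u^x\in F\}$. Since $L/\Lambda$ is an $l$-primary torsion group, $\Lambda$ is a
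$\Z_{(l)}$-submodule spanning~$L$.

The rule $t^x\mapsto u^x$ defines a point $\xi\colon\Spec F_\infty\rarrow X_L$. Let
$y=(y_1,\dots,y_n)$ be a configuration on $\Spec F$, and fix an index~$a$. Write
$y_i-y_a=c_iu^{x_i}$ for $i\ne a$. The functions $c_it^{x_i}$, together with $0$ in the
$a$-th place, form a configuration on~$X_L$. It defines a morphism
\begin{equation}  \label{lifting}
 \phi_a\colon X_L\rarrow M_n\qquad\text{with}\qquad\phi_a\circ\xi=y\in M_n(F).
\end{equation}
Thus all the homomorphisms $\rho_y|_N$ factorize through $\xi_*\colon N\rarrow\pi(X_L)$.
By Theorem~2, the map $\xi_*$ is injective.

Define the \emph{depth filtration} on $\O(N)$ as the image of the coaugmentation filtration
under the surjection $\O(\pi(X_L))\rarrow\O(N)$. Let $Q$ be the associated graded Hopf
algebra, and put $A=A_L$. By Lemma~\ref{toric-cohomology} and
Theorem~\ref{koszul-cohomology}, we have a surjective morphism of connected graded Hopf algebras
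$$
 p\colon A^?=\gr\O(\pi(X_L))\rarrow Q.
$$

\subsection{Reduction of depth}  \label{depth-drop}

\begin{lem}
Let $\phi\colon X_L\rarrow M_n$ be a $k$-morphism such that the point $y=\phi\circ\xi$ is defined
over~$F$. Then the composition $\beta=p\circ\phi^*\colon H^*(M_n)^?\rarrow Q$ vanishes in positive
degrees.
\end{lem}

\begin{proof}
Use a geometric point over $\xi$ as the base point. Then $\beta$ is the associated graded
map of $\rho_y^*\colon\O(P_n)\rarrow\O(N)$. So it depends on $y$ only, and can be computed using
any of the morphisms~\eqref{lifting}.

Let $\kappa_a$ be the endomorphism of the algebra $H^*(M_n)$ that annihilates the generators
$\{z_i-z_a\}$ and fixes the other ones. It is well defined, since it annihilates every
term of any Arnold relation involving the index~$a$. We have
$\phi_a^*\{z_i-z_a\}=\{c_it^{x_i}\}=0$, so $\phi_a^*=\phi_a^*\kappa_a$ on $H^1(M_n)$, and
therefore on $H^*(M_n)^?$. Hence $\beta=\beta\kappa_a$ for every~$a$. But the composition
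$\kappa_1\dotsm\kappa_n$ annihilates $H^1(M_n)$.
\end{proof}

\subsection{Coefficients of the primitives}  \label{coefficients}

\begin{lem}
Let $R$ be a thin set of lines in a finite-dimensional subspace $L_0\sub L$. Then there is a
lattice $\Gamma\sub L_0^\vee$ such that $p$ annihilates $C_n(V_R^\Gamma)$ for all $n>0$.
\end{lem}

\begin{proof}
Choose a basis of $L_0$ contained in $\Lambda$, and let $\Gamma_0$ be the lattice spanned by the
dual basis. By~\ref{thin}, there is a rational form $\delta$ not vanishing on the lines from
$\F_1(R)$. Dividing it by a power of $l$, we make it dominant for $(R,\Gamma)$, where
$\Gamma=\Gamma_0+\Z_l\delta$.

Let $0\ne w\in C_n(V_R^\Gamma)$, $n>0$. By Lemma~\ref{translations}, $w$ is a tensor in finitely many
distinct classes $v_i=\{1-c_it^{x_i}\}$, $i=1,\dots,q$, where $x_i$ lie on lines from $R$ and
$\delta(x_i)=1/m$ for a single $m$ prime to~$l$. By dominance, the coordinates of $x_i$ in our
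basis are $l$-integral. So $x_i\in\Lambda$.

Put $s=t^{x_1}$ and $y_i=c_i^{-1}t^{x_1-x_i}$; then $\{s-y_i\}=v_i$. The tuple
$(y_1,\dots,y_q)$ is a configuration on $X_{\Ker\delta}$, and $(y_1,\dots,y_q,s)$ is a
configuration on $X_{L_0}$. The latter defines a morphism $\phi\colon X_{L_0}\rarrow M_{q+1}$.
The map $\phi^*$ is a morphism from the layer $H^*(M_{q+1})$ over $H^*(M_q)$ to the layer $A_{L_0}$
over $A_{\Ker\delta}$, taking $a_{i,q+1}$ to~$v_i$. Lift $w$ to a tensor $\tilde w$ in the
classes $a_{i,q+1}$. By~\ref{integrals},
$$
 w=I(w)=\phi^*I(\tilde w),\qquad\text{where}\quad I(\tilde w)\in H^*(M_{q+1})^?.
$$
Since $x_i\in\Lambda$, the functions $s$ and $y_i$ take values in $F$ at the point~$\xi$.
So $p(w)=0$ by Lemma~\ref{depth-drop}, applied to the composition $X_L\rarrow X_{L_0}\rarrow M_{q+1}$.
\end{proof}

\subsection{Restriction of cohomology classes}  \label{restriction}

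\begin{prop}
For every right $A^?$-comodule $M$, the restriction map $H^2(A^?,M)\rarrow H^2(Q,M)$ is zero.
\end{prop}

\begin{proof}
A comodule is the union of its finite-dimensional subcomodules, so we may assume that $M$ has
finite dimension~$m$. Choose a flag of subcomodules $0=M^{(0)}\sub\dots\sub M^{(m)}=M$ with trivial
one-dimensional quotients. Represent a given class by a cocycle $c\in M\ot A^2$, as
in~\eqref{comodule-cohomology}. There is a finite set of lines $R_0$ such that
$c\in M\ot A_{R_0}$ and the component $M\rarrow M\ot A^1$ of the coaction lands in
$M\ot V_{R_0}$. We work in the subspace $L_0$ spanned by~$R_0$.

Using Proposition~\ref{vanishing}, define thin sets $R_{i+1}=R_i^+$ for $0\le i<m$. Choose a
lattice $\Gamma_m$ by applying Lemma~\ref{coefficients} to~$R_m$. Then choose successively
lattices $\Gamma_m\sub\Gamma_{m-1}\sub\dots\sub\Gamma_0$ so that all the maps
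\begin{equation}  \label{zero-maps}
 H^2K(R_i,\Gamma_i)\rarrow H^2K(R_{i+1},\Gamma_{i+1})
\end{equation}
are zero.

The subcoalgebra $S_i=C(V_{R_i}^{\Gamma_i})\sub A^?$ is a right comodule over the Hopf
algebra~$A^?$. The cohomology of the tensor product comodule $M\ot S_i$ is computed by the
complex $M\ot S_i\ot A$. Its differential is the sum of two terms, coming from the coactions in $M$ and
in~$S_i$. So $T_i=M\ot S_i\ot A_{R_i}$ is a subcomplex, and the flag in $M$ induces a
filtration of $T_i$ with the successive quotients $K(R_i,\Gamma_i)$.

Since the maps~\eqref{zero-maps} are zero, a $2$-cocycle in the $a$-th term of the filtration
of $T_i$ is cohomologous in $T_{i+1}$ to a cocycle in the $(a-1)$-th term. Thus the image of $c$
in $T_0$ becomes a coboundary in~$T_m$. In particular, our class is annihilated by the morphism of comodules
$M\rarrow M\ot S_m$, $v\mapsto v\ot1$.

By the choice of $\Gamma_m$, the map $p$ vanishes on $S_m$ in positive degrees. This means that the counit
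$S_m\rarrow\Fl$ is a morphism of $Q$-comodules. Hence the embedding $M\rarrow M\ot S_m$
splits over $Q$, and our class vanishes in $H^2(Q,M)$.
\end{proof}

\subsection{Proof of Theorem~1}
A connected graded Hopf algebra is a cofree comodule over any of its graded quotient Hopf
algebras~\cite[Theorem~4.7]{MM}. So the functor of coinduction from $Q$-comodules to
$A^?$-comodules is exact. Let $M$ be coinduced from the trivial comodule. By Shapiro's lemma,
the composition
$$
 H^2(A^?,M)\rarrow H^2(Q,M)\rarrow H^2(Q,\Fl)
$$
is an isomorphism. By Proposition~\ref{restriction}, it follows that $H^2(Q,\Fl)=0$.

The complex of continuous cochains of $N$ is the cobar-complex of $\O(N)$. The depth filtration
induces on it an exhaustive increasing filtration indexed by the nonnegative integers, whose
associated graded complex is the cobar-complex of~$Q$. Therefore $H^2(N,\Fl)=0$, and $N$ is a
free pro-$l$-group~\cite[Chapter~I, \S4.2]{Ser}. \qed

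\section{Conclusions}  \label{conclusions-secn}

\subsection{Proof of Bogomolov's conjecture}
Let $K$ contain an algebraically closed subfield, and let $P\sub G_K$ be a closed
pro-$l$-subgroup. If $K$ has characteristic~$l$, then all such subgroups are
free~\cite[Chapter~II, \S2.2]{Ser}. Otherwise, replace $K$ with its perfect closure and let $F$ be
the fixed field of~$P$. All the finite extensions of $F$ have $l$-power degrees. For a prime
$q\ne l$ and $a\in F^*$, the polynomial $T^q-a$ is therefore reducible, so it has a root in~$F$. Thus
Theorem~1 applies to $F$, and $G_F^{(l)}=P$. \qed

\medskip
In positive characteristic different from~$l$ it is enough to assume that $K$ contains all the $l$-power roots of unity,
since the field $F$ then contains the algebraic closure of the prime field.

\subsection{Tate motives and the Steinberg ideal}
Let $F\supset k$. According to~\cite[Subsection~9.3]{Pmot}, mixed Tate motives over $F$ with
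coefficients $\Z/l$ are finite filtered $G_F$-modules with trivial action on the successive
quotients. Theorem~2 implies that the underlying Galois module of any such motive is a subquotient of
a unipotent representation of a pure braid group, pulled back along an $F$-point. Indeed, the
functions pulled back in this way exhaust $\O(G_F^{(l)})$. So, if the weights are disregarded, all these
motives come from multiple polylogarithms with arguments in~$F$.

Suppose now that $G_F$ is a pro-$l$-group, and let $G_F^{\mathrm{ab}}=G_F/N$. By Theorem~1, the
Hochschild--Serre spectral sequence for $N\sub G_F$ has two rows. Its edge map
$\bigwedge^n(F^*/l)\rarrow H^n(G_F,\Fl)$ is surjective by the norm residue theorem~\cite{Voev}. So we
obtain exact sequences
$$
 \textstyle 0\rarrow H^{n-2}(G_F^{\mathrm{ab}},\,F_\infty^*/l)\rarrow\bigwedge^n(F^*/l)
 \rarrow K_n^{\mathrm M}(F)/l\rarrow0.
$$
The ideal of Steinberg relations, conjectured in~\cite{Pbog} to be a Koszul module, is thus the
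cohomology of one module over an abelian group.

\subsection{Remaining questions}  \label{remaining}
Roots of degree prime to $l$ enter our proof through the equations $\delta(x)=1$, as in
Example~\ref{pencils}. We do not know how to avoid them. Hence we have not proved the freeness of the
commutator subgroup of $G_F^{(l)}$ for a field such as $F=\mathbb C(t_1,t_2)$ itself.

The Koszulity conjectures of~\cite{Pmot} concern the coaugmentation filtration of
$\O(G_F^{(l)})$. Our proof of Theorem~2 does not show that a function of degree $n$ on $G_F^{(l)}$ comes
from a function of the same degree on a braid group. It would be interesting to know whether this
is true.

\end{document}
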